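\documentclass[conference]{IEEEtran}
\usepackage{amsmath,amssymb,cite}

\newcommand{\G}{{\mathcal G}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\Zq}{{\mathbb Z}_q}
\newcommand{\bx}{{\boldsymbol x}}
\newcommand{\bs}{{\boldsymbol s}}
\newcommand{\bh}{{\boldsymbol h}}
\newcommand{\fkE}{{\mathfrak E}}
\newcommand{\fkD}{{\mathfrak D}}
\newcommand{\val}{{\sf val}}
\newcommand{\NEXP}{{\sf NEXP}}
\newcommand{\NP}{{\sf NP}}
\newcommand{\vep}{\varepsilon}

\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newenvironment{pf}{\begin{IEEEproof}}{\end{IEEEproof}\medskip}

\begin{document}

\title{Optimal Index Coding over Any Fixed Alphabet\\ is NEXP-Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

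\begin{abstract}
\boldmath
The complexity of the Index Coding with Side Information (ICSI) problem is determined for general, not necessarily linear, codes over a fixed alphabet. It is shown that for every alphabet size $q\ge2$, deciding whether a side information digraph has an index code of a given length is complete for nondeterministic exponential time. For $n$ messages, the hardness persists if an additive error of $n^{1-\vep}$ in the length is allowed, and if the code has to work only on a $q^{-n^{1-\vep}}$ fraction of the message vectors. It follows, with no unproved assumption, that the optimal length cannot be computed in polynomial time, and that it has no characterization by short, efficiently checkable certificates, such as the min-rank provides for linear codes. The same completeness holds for block secure index codes. We also answer a question of Dau, Skachek, and Chee (2011) by proving that maximizing the minimum distance of a binary linear index code is NP-hard.
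\end{abstract}

\section{Introduction}
\label{sec:intro}

In the Index Coding with Side Information (ICSI) problem of Birk and Kol~\cite{BirkKol}, a sender holds $n$ messages. Each receiver wants one of them and already owns some of the others. The sender has to satisfy all receivers with as few broadcast symbols as possible. The problem models on-demand delivery of content to clients with caches, and it is closely related to network coding~\cite{ElRouayheb,Effros} and to distributed storage~\cite{Mazumdar}.

Bar-Yossef \emph{et al.}~\cite{Yossef} showed that the shortest scalar \emph{linear} index code is given by the min-rank of the side information graph, and they conjectured that nonlinear codes do no better. Lubetzky and Stav~\cite{LubetzkyStav} refuted this conjecture. This left a basic question. Is there some other compact description of optimal index codes, and how hard is it to find their length? A code is a table with $q^n$ entries, so the obvious upper bound is nondeterministic exponential time ($\NEXP$).

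The following toy example shows where the difficulty comes from. Three bits can describe a two-bit word $\sigma$ together with two extra bits, provided that the extra bits are needed for only one value of $\sigma$. Indeed, $4+1+1+1\le 8$, whereas $4+4+1+1>8$. Now take four such channels, each with a word of its own, and insist that at all times one of them carries its extra bits. No fixed choice of that channel works. A choice that depends on the sum of the four words does work. Thus an instance can \emph{force} the code to make decisions that vary with the messages. The messages then act as the coins of a verifier, and a code has to answer correctly for each of exponentially many outcomes.

The hardness results known to us for index coding over a fixed alphabet are at the level of $\NP$. Computing the min-rank is NP-hard~\cite{Peeters}, already for digraphs of binary min-rank two~\cite{DauExtreme}, and so is approximating it within any constant factor~\cite{ChawinHaviv}. For nonlinear codes, Langberg and Sprintson~\cite{LangbergSprintson} ruled out constant factors under a variant of the Unique Games Conjecture. When the alphabet is \emph{not} fixed, solvability of network coding problems is undecidable, by work of Li~\cite{LiFixed,LiUndecidable} and of K\"uhne and Yashfe~\cite{KuhneYashfe}. These theorems rest on the unbounded alphabet size. Bridoux \emph{et al.}~\cite{Bridoux} proved $\NEXP$-completeness for maximizing the number of fixed points of a Boolean network on a \emph{signed} digraph. There the signs impose monotonicity on the local functions, and index coding has no such constraints.

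In this paper, we show that the obvious upper bound is the truth. For every $q\ge2$, deciding whether a digraph has a $q$-ary index code of a given length is $\NEXP$-complete. Moreover, it is $\NEXP$-hard to distinguish between the following two cases:
\begin{itemize}
\item[(i)] some code meets the acyclic subgraph bound of~\cite{Yossef} with equality;
\item[(ii)] even with $n^{1-\vep}$ additional transmissions, every scheme fails on all but a $q^{-n^{1-\vep}}$ fraction of the message vectors.
\end{itemize}
Since $\NEXP$ is known to differ from ${\sf P}$ and from $\NP$, the resulting lower bounds are unconditional. In particular, there is no analog of the min-rank characterization for general codes.

We then turn to security. Dau, Skachek, and Chee~\cite{DauSecurity} introduced block security and tied it, for linear codes, to the minimum distance of the code spanned by the transmissions. They left open how to design an index code with the best security, and suggested that this is hard. We prove that their problem is NP-hard, and that finding the shortest block secure code among all codes is $\NEXP$-complete.

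Several ingredients come from earlier work. The passage between networks and index codes in Section~\ref{sec:icsi} is standard~\cite{Riis,ElRouayheb,Effros}. Switches whose states depend on other messages, and counting constraints on those states, appear in Li's reduction from periodic tiling~\cite{LiFixed}, which uses edges of several prescribed sizes. Our masks are in the spirit of the butterfly gadget of Dougherty and Zeger~\cite{DoughertyZeger}. What is added here is a logic based only on the \emph{number of values} that a symbol takes. It works over a single alphabet of any size, and it tolerates decoding errors.

Section~\ref{sec:prelim} recalls the proof systems that we simulate, and Section~\ref{sec:icsi} gives the model. The reduction and the main theorem are in Section~\ref{sec:main}. Block security is treated in Section~\ref{sec:security}, and Section~\ref{sec:conclusion} lists open questions.

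\section{Preliminaries}
\label{sec:prelim}

Throughout, $q\ge2$ is a fixed integer, not necessarily a prime power. We write $\Zq=\{0,1,\ldots,q-1\}$, with addition modulo $q$, and $[n]=\{1,\ldots,n\}$. The restriction of a vector $\bx$ to an index set $B$ is $\bx_B$. See~\cite{AroraBarak} for complexity classes and the time hierarchy theorems.

In a \emph{two-prover protocol}, a polynomial-time verifier with input $\omega$ draws a uniform string $\rho\in\{0,1\}^k$ and computes two questions $Q_1(\rho)$ and $Q_2(\rho)$. For $h=1,2$, prover $h$ is a function $\Pi_h$ from questions to binary answers. The verifier accepts or rejects on the basis of $\omega$, $\rho$, $\Pi_1(Q_1(\rho))$, and $\Pi_2(Q_2(\rho))$. All lengths are determined by $\omega$ and are polynomial in $|\omega|$.

\medskip
\begin{theorem}[\cite{BFL,FeigeLovasz}]
\label{thm:mip}
Every $L\in\NEXP$ has a two-prover protocol with the following properties. If $\omega\in L$, then some provers are accepted for every $\rho$. If $\omega\notin L$, then all provers are accepted with probability at most $1/2$.
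\end{theorem}
\medskip

\begin{remark}
\label{rem:questions}
We may assume that the questions are words over $\Zq$, and that each of their symbols takes each value with probability more than $1/(2q)$. To arrange this, replace every bit $t$ of a question by the pair $(\theta,\theta+t)\in\Zq^2$, where $\theta$ is a fresh uniform $\lceil\log_2q\rceil$-bit integer reduced modulo $q$. A prover can recover the old question from the new one. Conversely, fixing all the $\theta$'s to their best values turns provers for the new protocol into equally good provers for the old one.
\end{remark}

\section{Index Codes and Networks}
\label{sec:icsi}

An instance of the ICSI problem is a digraph $\G$ on a set $V$ of $n$ vertices. Receiver $v\in V$ requests $x_v\in\Zq$ and owns $\bx_{\X_v}$, where $\X_v\subseteq V\setminus\{v\}$ is the set of out-neighbors of $v$. We say that $v$ \emph{sees} the vertices in $\X_v$. This is the case of one receiver per message, so our hardness results also cover the more general model of~\cite{DauSecurity}.

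\medskip
\begin{definition}
A \emph{scheme} of length $N$ consists of an encoder $\fkE:\Zq^V\to\Zq^N$ and decoders $\fkD_v$, $v\in V$. It \emph{succeeds} on $\bx$ if $\fkD_v(\fkE(\bx),\bx_{\X_v})=x_v$ for all $v$. It is an \emph{index code} if it succeeds on every $\bx$. The least length of an index code is denoted by $\ell_q(\G)$.
\end{definition}
\medskip

\begin{definition}
A \emph{network} is a digraph $\G$ with a partition $V=S\cup T$ such that $T$ induces an acyclic subgraph. The vertices of $S$ are \emph{sources}, and those of $T$ are \emph{links}. A \emph{strategy} is a family of functions $\varphi_v:\Zq^{\X_v}\to\Zq$, $v\in V$.
\end{definition}
\medskip

Fix a strategy. By acyclicity, every $\bs\in\Zq^S$ extends to a unique $\hat\bx\in\Zq^V$ such that $\hat x_v=\varphi_v(\hat\bx_{\X_v})$ for all links $v$. We call $\hat x_v$ the \emph{value of $v$ at $\bs$}. The vector $\bs$ is \emph{good} if the same equation also holds for all sources $v$. Let $\val(\G)$ be the largest fraction of good vectors over all strategies. We shall often use the following immediate fact.

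\smallskip
\begin{itemize}
\item[($*$)] If $\bs$ and $\bs'$ are good, $v$ is a source, and every vertex seen by $v$ has the same value at $\bs$ and at $\bs'$, then $s_v=s'_v$.
\end{itemize}

\medskip
\begin{lemma}
\label{lem:network}
Let $\G$ be a network, and let $r\G$ be the disjoint union of $r$ copies of $\G$.
\begin{enumerate}
\item A scheme of length $N$ for $r\G$ succeeds on at most a $q^{N-r|T|}\,\val(\G)^r$ fraction of the message vectors.
\item If $\val(\G)=1$, then $\ell_q(r\G)=r|T|$.
\end{enumerate}
\end{lemma}
\medskip

\begin{pf}
1) Fix a broadcast word. The decoders, applied to this word, form a strategy for each copy of $\G$. Suppose that $\bx$ is encoded by this word and that the scheme succeeds on $\bx$. Then in each copy $\bx$ is the extension of a good vector. Hence there are at most $(\val(\G)q^{|S|})^r$ such $\bx$. Sum over the $q^N$ words and divide by $q^{r|S|+r|T|}$.

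2) The lower bound follows from 1). For the upper bound it suffices to take $r=1$. Use a strategy for which all vectors are good. Given $\bx$, the sender extends $\bx_S$ to $\hat\bx$ and broadcasts $x_w+\hat x_w$ for each link $w$. Every receiver $v$ then knows $\hat x_w$ for all $w\in\X_v$, and so computes $\hat x_v=\varphi_v(\hat\bx_{\X_v})$. For a source, $\hat x_v=x_v$. A link subtracts $\hat x_v$ from its own broadcast symbol.
\end{pf}

\section{The Complexity of Optimal Index Codes}
\label{sec:main}

Fix $L\in\NEXP$, a protocol as in Theorem~\ref{thm:mip} and Remark~\ref{rem:questions}, and an input $\omega$. We construct a network whose value is $1$ if $\omega\in L$, and is noticeably smaller otherwise.

\subsection{Constants and a Formula}

Let $p$ be the least prime factor of $q$. Let $a$ be the least integer with $p^a>q$, so that $a\ge2$, and put $P=p^a$. Let $b$ be the least integer with $q^b\ge P$. Then
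\begin{equation}
\label{eq:P}
q<P\le q^b<P^2 .
\end{equation}
Put $J=\lfloor q^b(q-1)/(P-1)\rfloor$. Then $1\le J<q^b$, and every integer $j$ satisfies
\begin{equation}
\label{eq:J}
jP+(q^b-j)\le q^{b+1}\iff j\le J .
\end{equation}
Finally, put $F=\lceil q^b/J\rceil$. Then
\begin{equation}
\label{eq:F}
F\ge2\quad\text{and}\quad (F-1)J\le q^b-1 .
\end{equation}
These constants depend only on $q$. For $q=2$ we get $P=4$, $b=2$, $J=1$, and $F=4$, as in the toy example.

Let $m=\lceil q^b\ln(4qk)\rceil$. We define a CNF formula $\Phi$ in the following Boolean variables:
\begin{itemize}
\item \emph{coins} $z_i$, for $i\in[km]$;
\item \emph{flags} $f_{i,c}$, for $i\in[km]$ and $c\in[F]$;
\item \emph{question variables}, $\lceil\log_2q\rceil$ for each symbol of each question;
\item \emph{answer variables}, one for each bit of each answer;
\item \emph{gate variables}, for the circuit described next.
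\end{itemize}
Split the coins into $k$ blocks of size $m$, and let $\rho(z)\in\{0,1\}^k$ list the parities of the blocks. Take a polynomial-size circuit which checks that the question variables encode $Q_1(\rho(z))$ and $Q_2(\rho(z))$, and that the verifier with random string $\rho(z)$ accepts the answer variables. The formula $\Phi$ contains the usual clauses, of at most three literals each, which say that every gate is computed correctly and that the output is $1$. For every $i$, it also contains the clauses
\begin{equation}
\label{eq:flags}
\bigvee_{c\in[F]}f_{i,c},\qquad f_{i,1}\to z_i,\qquad f_{i,c}\to\neg z_i\quad(c\ge2).
\end{equation}
We write a literal as a pair $\lambda=(\xi,\beta)$, which is true when the variable $\xi$ equals $\beta\in\{0,1\}$. A clause is a nonempty set of literals.

\subsection{The Network}

\textbf{Construction A:} The sources are of three kinds: \emph{seeds}, \emph{loads}, and \emph{masks}. The links are \emph{relays}, \emph{rails}, and \emph{bundle links}. Let $W$ denote the set of all seeds and $M$ the set of all masks.

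\emph{Seeds.} For each flag $f_{i,c}$ there is a group $W_{i,c}$ of $b$ seeds. Put $W_i=\bigcup_cW_{i,c}$. What the seeds see is specified at the end.

\emph{Relays.} For each symbol of each question there is one relay. It sees $W$.

\emph{Control sets.} Each variable $\xi$ is given a set $\Gamma(\xi)$ of vertices. For $z_i$ and $f_{i,c}$, it is $W_i$. For a question variable, it consists of the one relay of the corresponding symbol. For an answer variable of prover $h$, it consists of all relays of question $h$. For a gate variable, it is $W$.

\emph{Loads and rails.} For each variable $\xi$, each of its two literals $\lambda$, and each $j\in{\mathbb Z}_a$, there are a load $u_{\lambda,j}$ and two rails $y^0_{\lambda,j}$ and $y^1_{\lambda,j}$. Each of the two rails sees $\{u_{\lambda,j}\}\cup\Gamma(\xi)\cup M$. The load sees its two rails and $W\cup M$.

\emph{Packings.} Let $H$ be a set of rails that belong to distinct loads, and let $e\ge1$. A \emph{packing of $H$ of width $e$} adds the following new vertices:
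\begin{itemize}
\item a \emph{bundle} of $e$ links, each of which sees $W$ and the loads of the rails in $H$;
\item for each $y\in H$, a mask that sees the bundle, the rail $y$, all of $W$, and all other masks in $M$.
\end{itemize}
Note that no bundle link sees a mask. The network contains the following packings, in which $j$ ranges over ${\mathbb Z}_a$.
\begin{itemize}
\item[(P1)] For each $\lambda$ and each $j$: the two rails $y^0_{\lambda,j}$ and $y^1_{\lambda,j+1}$, with width $1$.
\item[(P2)] For each variable $\xi$: the $2a$ rails $y^0_{\lambda,j}$ with $\lambda\in\{(\xi,0),(\xi,1)\}$, with width $b$.
\item[(P3)] For each clause $C$ of $\Phi$: the $a|C|$ rails $y^1_{\lambda,j}$ with $\lambda\in C$, with width $a|C|-1$.
\item[(P4)] For each flag $f_{i,c}$: the $a$ rails $y^0_{\lambda,j}$ with $\lambda=(f_{i,c},1)$, with width $b+1$.
\end{itemize}
Finally, each seed in $W_{i,c}$ sees $W\setminus W_{i,c}$ and the bundle of the packing (P4) of $f_{i,c}$.

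\medskip
Call the resulting digraph $\G_\omega$, and let $n_0$ be its number of vertices. It is computable from $\omega$ in polynomial time. Relays and bundle links see only sources, and rails see only sources and relays. Hence $\G_\omega$ is a network.

Informally, a load must be split between its two rails, and a packing limits how many values a set of rails can take. A literal is true when its rails $y^0$ carry a nontrivial part of their loads.

\medskip
\begin{lemma}
\label{lem:complete}
If $\omega\in L$, then $\val(\G_\omega)=1$.
\end{lemma}
\medskip

\begin{pf}
Fix provers that are always accepted. Partition $\Zq^b$ into $F$ sets $K_1,\ldots,K_F$, each of size at most $J$. Given the seeds, let $\sigma_i=\sum_c\bs_{W_{i,c}}\in\Zq^b$. Put $f_{i,c}=1$ if $\sigma_i\in K_c$, and $f_{i,c}=0$ otherwise. Put $z_i=f_{i,1}$. Let the relays carry the symbols of $Q_1(\rho(z))$ and $Q_2(\rho(z))$. Set the question, answer, and gate variables accordingly. This assignment satisfies $\Phi$. It is determined by the seeds, and each variable $\xi$ is a function of the values on $\Gamma(\xi)$.

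Let $u\in\Zq$ be the value of a load $u_{\lambda,j}$. Define the \emph{parts} of its rails $y^0_{\lambda,j}$ and $y^1_{\lambda,j}$ to be
\[
\begin{cases}
(u\bmod p,\ \lfloor u/p\rfloor) & \text{if $\lambda$ is true},\\
(0,\ u) & \text{if $\lambda$ is false}.
\end{cases}
\]
Each rail carries its part plus the sum of all masks. A load sees the masks and the seeds, so it recovers both parts, and hence its own value.

Fix the seeds, and count the possible tuples of parts of the rails in a packing. In (P1) there are $q$ of them. In (P2) there are $P\le q^b$. In (P3) some literal is true, so there are at most $q^{a|C|}/P\le q^{a|C|-1}$. In each of these cases, let the bundle carry the index of the actual tuple in a list that depends only on the seeds.

For the packing (P4) of $f_{i,c}$, fix only the seeds outside $W_{i,c}$. The flag equals $1$ for exactly $|K_c|$ values of $\bs_{W_{i,c}}$. So the number of possible pairs $(\bs_{W_{i,c}},\text{tuple of parts})$ is
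\[
|K_c|P+(q^b-|K_c|)\le q^{b+1},
\]
by~\eqref{eq:J}. Let the bundle carry the index of the actual pair. Then the seeds in $W_{i,c}$ recover their values.

It remains to consider a mask, attached to a rail $y$ in some packing. From the bundle and the seeds it learns the part of $y$. It subtracts this part and all other masks from the value of $y$, and obtains its own value. Thus every vector is good.
\end{pf}

\subsection{From a Strategy to an Assignment}

In this subsection and the next, we fix an arbitrary strategy for $\G_\omega$. Let $\delta$ be the fraction of vectors that are not good.

The \emph{region} of a packing consists of the loads of its rails and of its own masks. For the packing (P4) of $f_{i,c}$, the region also includes $W_{i,c}$. Every region has at most $R=2a\max\{3,F\}+b$ elements. We call $\bs$ \emph{safe} if, for every packing, all vectors that agree with $\bs$ outside its region are good. There are at most $n_0$ packings. By the union bound, a uniform $\bs$ satisfies
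\begin{equation}
\label{eq:safe}
\Pr(\bs\text{ is not safe})\le n_0q^R\delta .
\end{equation}

For a rail $y$, let $d_y(\bs)\ge1$ be the number of values that $y$ takes when its load runs over $\Zq$ and all other sources are as in $\bs$. If $y$ belongs to the variable $\xi$, then $d_y(\bs)$ depends only on the masks and on the values on $\Gamma(\xi)$.

\medskip
\begin{lemma}
\label{lem:packing}
Let $\bs$ be safe.
\begin{enumerate}
\item The two rails $y,y'$ of any load satisfy $d_y(\bs)\,d_{y'}(\bs)\ge q$.
\item Each packing of a set $H$, of width $e$, satisfies $\prod_{y\in H}d_y(\bs)\le q^e$.
\item The packing (P4) of $f_{i,c}$, with set of rails $H$, satisfies
\[
\sum_{\bs'}\ \prod_{y\in H}d_y(\bs')\le q^{b+1},
\]
where $\bs'$ runs over the $q^b$ vectors that agree with $\bs$ outside $W_{i,c}$.
\end{enumerate}
\end{lemma}
\medskip

\begin{pf}
1) Every load lies in the region of some packing, so changing it in $\bs$ gives only good vectors. By ($*$), the pair $(y,y')$ takes $q$ distinct values on these vectors.

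2) Let $\Omega$ be the set of vectors that agree with $\bs$ outside the region of the packing. All of them are good. Suppose that $\bs',\bs''\in\Omega$ differ only in loads, and that the bundle has the same value at both. We claim that every $y\in H$ has the same value at both.

Let $v$ be the mask attached to $y$ in this packing, and let $v$ run over $\Zq$ in $\bs''$. Among the vertices seen by $v$, only $y$ can change. By ($*$), the rail $y$ takes $q$ distinct values, that is, all values. So for one of these $q$ vectors, say $\bs^\circ$, the rail $y$ has the same value as at $\bs'$. Now $v$ sees the same values at $\bs^\circ$ and at $\bs'$. By ($*$), we get $s^\circ_v=s'_v=s''_v$. Hence $\bs^\circ=\bs''$, which proves the claim.

Next, start from any $\bs'\in\Omega$ and vary the loads of the rails in $H$. These loads are distinct, and each rail depends on no load but its own. So the tuple of rails takes $\prod_{y\in H}d_y(\bs')$ values. By the claim, the bundle takes at least as many values. Taking $\bs'=\bs$ gives 2).

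3) Apply the last paragraph to each $\bs'$ in the sum. The seeds in $W_{i,c}$ see only the bundle and the seeds outside $W_{i,c}$. By ($*$), the sets of bundle values obtained from different $\bs'$ are disjoint. The bundle has $q^{b+1}$ possible values.
\end{pf}

For every $\bs$, define an assignment $A(\bs)$ as follows. Put $A_\xi(\bs)=1$ if the rail $y=y^0_{(\xi,1),0}$ has $d_y(\bs)>1$, and put $A_\xi(\bs)=0$ otherwise.

\medskip
\begin{lemma}
\label{lem:logic}
\mbox{}
\begin{enumerate}
\item If $\bs$ is safe, then $A(\bs)$ satisfies $\Phi$.
\item Fix all sources outside $W_{i,c}$. Of the resulting $q^b$ vectors, at most $J$ are safe and assign $1$ to $f_{i,c}$.
\end{enumerate}
\end{lemma}
\medskip

\begin{pf}
Let $\bs$ be safe and let $\lambda$ be a literal. Write $d^0_j$ and $d^1_j$ for the numbers $d_y(\bs)$ of the rails $y^0_{\lambda,j}$ and $y^1_{\lambda,j}$. By (P1) and Lemma~\ref{lem:packing},
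\[
d^0_j\,d^1_{j+1}\le q\le d^0_{j+1}\,d^1_{j+1}\qquad\text{for all }j\in{\mathbb Z}_a .
\]
Hence $d^0_j\le d^0_{j+1}$ all around the cycle. So the numbers $d^0_j$ have a common value $d_\lambda$, and $d_\lambda d^1_j=q$ for all $j$. In particular $d_\lambda$ divides $q$, and therefore
\begin{equation}
\label{eq:jump}
d_\lambda=1\quad\text{or}\quad d_\lambda\ge p .
\end{equation}

1) Suppose that both literals of a variable had $d_\lambda>1$. Then (P2) and~\eqref{eq:jump} would give $P^2\le q^b$, contrary to~\eqref{eq:P}. It follows that every literal with $d_\lambda>1$ is true under $A(\bs)$. Now suppose that all literals of a clause $C$ had $d_\lambda=1$. Then each of their rails $y^1_{\lambda,j}$ would have $d_y(\bs)=q$, and (P3) would give $q^{a|C|}\le q^{a|C|-1}$. Thus every clause contains a true literal.

2) Let $j$ be the number in question, and assume that $j\ge1$. Apply part 3) of Lemma~\ref{lem:packing} to one of these $j$ vectors. By~\eqref{eq:jump}, each of the $j$ vectors contributes at least $p^a=P$ to the sum. Every other vector contributes at least $1$. Hence $j\le J$ by~\eqref{eq:J}.
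\end{pf}

\subsection{From a Strategy to Provers}

\begin{lemma}
\label{lem:sound}
If $\omega\notin L$, then $\val(\G_\omega)<1-\delta_0$, where $\delta_0=1/(4n_0q^{R+b})$.
\end{lemma}
\medskip

\begin{pf}
Suppose that some strategy has $\delta\le\delta_0$. We construct provers that are accepted with probability more than $1/2$.

Put $\eta=q^{-b}/4$. By~\eqref{eq:safe} and averaging, we can fix the values of all loads and masks so that, for uniform seeds, $\bs$ is safe with probability at least $1-\eta$. From now on only the seeds are random. Each $A_\xi$ is now a function of the values on $\Gamma(\xi)$. We write $z_i$ and $f_{i,c}$ for the values that $A(\bs)$ gives to these variables.

\emph{The coins.} Let $E_{i,c}$ be the event that $\bs$ is safe and $f_{i,c}=1$. By part 2) of Lemma~\ref{lem:logic}, we have $\Pr(E_{i,c})\le J/q^b$ for all $c$. By part 1) and~\eqref{eq:flags}, every safe $\bs$ lies in one of the events $E_{i,1},\ldots,E_{i,F}$. Using~\eqref{eq:F}, we obtain for every $c$ that
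\[
\Pr(E_{i,c})\ge1-\eta-\frac{(F-1)J}{q^b}\ge q^{-b}-\eta\ge\frac{q^{-b}}2 .
\]
On $E_{i,1}$ we have $z_i=1$, and on $E_{i,2}$ we have $z_i=0$. Hence $|{\mathbb E}(-1)^{z_i}|\le1-q^{-b}$. The coins are independent, because $z_i$ is a function of $\bs_{W_i}$. So the total variation distance between $\rho(z)$ and a uniform string is at most
\begin{equation}
\label{eq:tv}
\frac k2\,(1-q^{-b})^m\le\frac1{8q}.
\end{equation}

\emph{The relays.} Consider one symbol of one question. By Remark~\ref{rem:questions} and~\eqref{eq:tv}, this symbol of $Q_h(\rho(z))$ takes each value in $\Zq$ with probability more than $3/(8q)$, which exceeds $\eta$. So it takes each value at some safe vector. At a safe vector, the corresponding question variables encode this symbol. These variables are a fixed function of the value of a single relay. The image of this function thus contains the encodings of all $q$ symbols. As the relay has only $q$ possible values, the function is a bijection onto these encodings.

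\emph{The provers.} Given a question, prover $h$ inverts these bijections and obtains a value for each relay of question $h$. The answer variables of prover $h$ are a fixed function of these values. The prover evaluates this function and returns the result.

If $\bs$ is safe, then on the questions $Q_1(\rho(z))$ and $Q_2(\rho(z))$ the provers return exactly the answer variables of $A(\bs)$. Since $A(\bs)$ satisfies $\Phi$, the verifier with random string $\rho(z)$ accepts. By~\eqref{eq:tv}, the verifier with a uniform random string accepts with probability at least
\[
1-\eta-\frac1{8q}\ge1-\frac18-\frac1{16}>\frac12 .
\]
This contradicts $\omega\notin L$.
\end{pf}

\subsection{The Main Theorem}

Lemmas~\ref{lem:network}, \ref{lem:complete}, and~\ref{lem:sound} now combine to give the main result.

\medskip
\begin{theorem}
\label{thm:main}
Let $q\ge2$ be any integer. Given a digraph $\G$ and an integer $N$, it is $\NEXP$-complete to decide whether $\ell_q(\G)\le N$.

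Moreover, let $0<\vep<1$ and $L\in\NEXP$. There is a polynomial-time map from inputs $\omega$ to pairs $(\G,N)$ with the following properties, where $n$ is the number of vertices of $\G$.
\begin{enumerate}
\item The digraph $\G$ has an acyclic induced subgraph on $N$ vertices.
\item If $\omega\in L$, then $\ell_q(\G)=N$.
\item If $\omega\notin L$, then every scheme for $\G$ of length at most $N+n^{1-\vep}$ succeeds on at most a $q^{-n^{1-\vep}}$ fraction of the message vectors.
\end{enumerate}
\end{theorem}
\medskip

\begin{pf}
For membership in $\NEXP$, we may assume $N\le n$. Guess the table of $\fkE$. Check that $\fkE(\bx)\ne\fkE(\bx')$ whenever some $v$ has $x_v\ne x'_v$ and $\bx_{\X_v}=\bx'_{\X_v}$. This takes time $q^{O(n)}$.

For hardness, choose a polynomially bounded integer $r\ge(2n_0\delta_0^{-1}\ln q)^{1/\vep}$. Put $\G=r\G_\omega$ and $N=r|T|$, where $T$ is the set of links of $\G_\omega$. The links of all copies give 1). Lemmas~\ref{lem:network} and~\ref{lem:complete} give 2). For 3), note that
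\[
n^{1-\vep}\le r^{1-\vep}n_0\le\frac{\delta_0r}{2\ln q}.
\]
By Lemmas~\ref{lem:network} and~\ref{lem:sound}, the fraction in question is at most $q^{n^{1-\vep}}e^{-\delta_0r}\le q^{-n^{1-\vep}}$.
\end{pf}

\begin{corollary}
\label{cor:unconditional}
Fix $q\ge2$ and $0<\vep<1$.
\begin{enumerate}
\item There is a $c>0$ such that no algorithm running in time $O(2^{n^c})$ approximates $\ell_q(\G)$ within an additive error of $n^{1-\vep}/2$.
\item No language in $\NP$ contains all pairs $(\G,N)$ with $\ell_q(\G)\le N$ and no pair with $\ell_q(\G)>N+n^{1-\vep}$.
\item Suppose that every $\G$ has an index code of length at most $\ell_q(\G)+n^{1-\vep}$ whose encoder and decoders have circuits of size polynomial in $n$. Then $\NEXP={\sf MA}$.
\end{enumerate}
\end{corollary}
\medskip

\begin{pf}
For 1), the time hierarchy theorem gives a language $L\in{\sf EXP}$ that cannot be decided in time $O(2^{|\omega|})$. In Theorem~\ref{thm:main} we have $n\le|\omega|^{c'}$ for some constant $c'$ and all long $\omega$. Take $c<1/c'$.

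For 2), such a language would give $\NEXP\subseteq\NP$, contrary to the nondeterministic time hierarchy theorem.

For 3), let the prover send the circuits of a scheme of length at most $N+n^{1-\vep}$ for the instance in Theorem~\ref{thm:main}. The verifier tests them on a constant number of random message vectors.
\end{pf}

\begin{remark}
Part 2) is the sense in which the min-rank has no nonlinear analog. Consider any family of index codes that have descriptions of polynomial size whose validity can be checked in polynomial time. On infinitely many instances, every code in the family is longer than the optimum by more than $n^{1-\vep}$.
\end{remark}
\medskip

\begin{remark}
Taking $q=2^t$ shows that the theorem covers vector codes of every fixed block length $t$. Also, $\val(\G_\omega)q^{|S|}$ is the largest number of solutions of a system $x_v=\varphi_v(\bx_{\X_v})$, $v\in V$. Its base-$q$ logarithm is the guessing number~\cite{Riis}, or storage capacity~\cite{Mazumdar}, of $\G_\omega$. So Lemmas~\ref{lem:complete} and~\ref{lem:sound} show that this parameter is $\NEXP$-hard to compute over every fixed alphabet.
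\end{remark}

\section{Block Secure Index Codes}
\label{sec:security}

\subsection{General Codes}

Let the messages be independent and uniform. We call an index code \emph{$d$-secure} if every set of $d-1$ messages is independent of the broadcast. In the terms of~\cite{DauSecurity}, such a code is $(d-1-t)$-block secure against all adversaries of strength $t$, for each $t\le d-2$. For a linear code, the largest such $d$ is the minimum distance of the code spanned by the columns of the encoding matrix~\cite{DauSecurity}.

\medskip
\begin{theorem}
Fix $q\ge2$ and $0<\vep<1$. Given $(\G,N,d)$, it is $\NEXP$-complete to decide whether $\G$ has a $d$-secure index code of length $N$. The problem remains hard when $d\ge n^{1-\vep}$ and it is promised that $\G$ has either such a code or no index code of length $N$ at all.
\end{theorem}
\medskip

\begin{pf}
Security can be checked from the table of $\fkE$ in time $q^{O(n)}$, so the problem is in $\NEXP$.

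Choose a polynomially bounded integer $d\ge n_0^{1/\vep}$, and put $N=|T|$. Replace each vertex $v$ of $\G_\omega$ by $d$ copies. Each copy sees the other copies of $v$ and all copies of the vertices in $\X_v$. The new digraph $\G$ has $n=dn_0\le d^{1+\vep}$ vertices, so $d\ge n^{1-\vep}$.

Let $\omega\in L$. Add up the messages of the $d$ copies of each vertex, and apply an index code of length $N$ for $\G_\omega$ to these $n_0$ sums. Every receiver decodes its own sum, and hence its own message. Any $d-1$ messages omit at least one copy of every vertex. They are therefore independent of the vector of sums, and so of the broadcast.

Let $\omega\notin L$. Since $\G_\omega$ is an induced subgraph of $\G$, Lemmas~\ref{lem:network} and~\ref{lem:sound} give $\ell_q(\G)\ge\ell_q(\G_\omega)>N$.
\end{pf}

\subsection{Linear Codes of Largest Minimum Distance}

A linear code $\C\subseteq{\mathbb F}_2^V$ is the column space of a linear index code for $\G$ if and only if, for every $v$, it contains a word that equals $1$ at $v$ and is supported in $\{v\}\cup\X_v$~\cite{DauSecurity}. The problem posed in~\cite{DauSecurity} is to find such a code of largest minimum distance. If no $\X_v$ is empty, then the even-weight code achieves distance two. The next value is already hard.

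\medskip
\begin{theorem}
It is NP-complete to decide whether a digraph has a binary linear index code of minimum distance at least three.
\end{theorem}
\medskip

\begin{pf}
Let $\bh(v)$, $v\in V$, be the columns of a parity-check matrix of $\C$. We ask for distinct nonzero vectors such that each $\bh(v)$ lies in the span of $\{\bh(w):w\in\X_v\}$. This is a problem in $\NP$.

We reduce from the $3$-colorability of a simple graph $K$. Introduce messages $w_1,w_2,w_3$, each of which sees the other two. For each vertex $i$ of $K$, introduce $a_i$, which sees $b_i,w_1,w_2$, and $b_i$, which sees $a_i,w_1,w_2$. For each edge $ij$, introduce $a_{ij}$, which sees $a_i,a_j$, and $b_{ij}$, which sees $b_i,b_j$.

Suppose that suitable vectors exist. Then $\bh(w_1)$, $\bh(w_2)$, and $\bh(w_3)$ are the three nonzero elements of a plane $U$. The vector $\bh(b_i)$ lies in the span of $\bh(a_i)$ and $U$. It is not in $U$, and it differs from $\bh(a_i)$. Hence
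\[
c_i=\bh(a_i)+\bh(b_i)\in U\setminus\{0\}.
\]
For an edge $ij$, distinctness forces $\bh(a_{ij})=\bh(a_i)+\bh(a_j)$ and $\bh(b_{ij})=\bh(b_i)+\bh(b_j)$. These two vectors differ, so $c_i\ne c_j$. Thus $i\mapsto c_i$ is a proper $3$-coloring.

Conversely, take a proper coloring $i\mapsto c_i$ by the nonzero elements of a plane $U$. Choose vectors $\bh(a_i)$ that are linearly independent modulo $U$, and define the other vectors by the formulas above. The span conditions hold. The only vectors that agree modulo $U$ are those of $w_1,w_2,w_3$, of a pair $a_i,b_i$, or of a pair $a_{ij},b_{ij}$. Within each of these groups the vectors are distinct, and none is zero.
\end{pf}

\section{Conclusions and Open Questions}
\label{sec:conclusion}

We have shown that the optimal length of an index code over any fixed alphabet is a $\NEXP$-complete problem, with or without a requirement of block security. The side information pattern alone can force a code to encode a pair of provers of exponential size. Consequently, no efficiently checkable family of codes is optimal, or even within an additive $n^{1-\vep}$ of optimal, on all instances.

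Two questions remain open. First, our instances are directed, and the construction uses this, since the masks see the seeds while the seeds do not see the masks. We do not know whether the problem is $\NEXP$-hard for symmetric side information.

Second, the gap in Theorem~\ref{thm:main} is additive. As a ratio, it is only guaranteed to be $1+n^{-\vep}$. A $\NEXP$-hardness result for a constant ratio would need a reduction that withstands a constant fraction of extra transmissions, and our packings do not.

\end{document}
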